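\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\diam}{\operatorname{diam}}

\title{Multigrid Methods for Kernel Interpolation and Kriging\\ on Arbitrary Point Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a V-cycle preconditioner for the dense systems of interpolation and kriging with a kernel whose native space is $H^s(\R^d)$, for any real $s>d/2$. Mat\'ern kernels are the main example. For $N$ points, the preconditioner is set up in $O(N\log N)$ operations and applied in $O(N)$ operations. The resulting condition number is bounded in terms of $d$ and the kernel alone, with no assumption on the position of the points or the size of the noise. As a consequence, the least $H^s$ norm of a function with $N$ prescribed values can be computed within a constant factor in $O(N\log N)$ operations.
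\end{abstract}

\noindent\hspace{1cm}{\bf Keywords.} scattered data, Mat\'ern kernels, multigrid methods, optimal preconditioning, Whitney extension problem

\section{Introduction}\label{sec1}

Kernel methods are a basic tool for scattered data. They appear as radial basis function interpolation in approximation theory, as kriging in geostatistics, and as Gaussian process regression in machine learning (see \cite{Stein,Wendland}). Given a set $X\subset\R^d$ of $N$ points and data $y\in\R^X$, all of them lead to the system
\begin{equation}\label{system}
Ac=y,\qquad A=K+D,\qquad K=\big(\Phi(x,x')\big)_{x,x'\in X}.
\end{equation}
Here $\Phi$ is a positive definite kernel, and $D=\operatorname{diag}(D_x)\ge0$ contains the noise variances. Exact interpolation corresponds to $D=0$. We consider kernels whose native space is the Sobolev space $H^s(\R^d)$. The most widely used is the Mat\'ern kernel
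\begin{equation}\label{matern}
\Phi(x,x')=t^\nu\,\mathrm{K}_\nu(t),\qquad t=\|x-x'\|_2,\qquad \nu=s-d/2>0,
\end{equation}
where $\mathrm{K}_\nu$ is the modified Bessel function of the second kind.

The matrix $A$ is dense, and it is very ill conditioned when points are close and the noise is small. An iterative solver therefore needs a fast product with $K$ and a preconditioner. The product is supplied by multipole methods \cite{FD,GR}. For the preconditioner, effective constructions were proposed in \cite{BCM,DLR,FGP}, but they come without a condition number bound that is uniform over all point sets.

The rigorous results restrict the points. In \cite{SCA}, difference filters give bounded condition numbers on the line and on regular grids. In \cite{FHNWW}, localized Lagrange bases are analyzed for quasi-uniform points. The strongest algorithmic results known to us are those of \cite{SKO,SSO}, where sparse Cholesky factors of accuracy $\varepsilon$ are computed, at best in $O(N\log^{2d}(N/\varepsilon))$ operations. They are proved for Green's functions of elliptic operators of integer order, with constants that depend on the homogeneity of the points. In \cite{AFM}, inverses of certain interpolation matrices are shown to have hierarchical matrix approximations; this is an existence result.

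For arbitrary points the question is a form of Whitney's extension problem. Indeed, $y^TK^{-1}y$ is the least squared native norm of a function that equals $y$ on $X$, so a uniform preconditioner computes this trace norm within a constant factor. Fefferman and Klartag \cite{FK} compute the trace norm of $C^m(\R^d)$ in $O(N\log N)$ operations. Fefferman, Israel and Luli \cite{FIL1,FIL2} do so for $W^{m,p}(\R^d)$ under the condition $p>d$, which excludes $p=2$ whenever $d\ge2$. For $p\le d$, special sets have been treated (see e.g., \cite{CI}). As far as we know, the problem for general sets in $H^s(\R^d)$, $d\geq2$, has remained open, even for thin plate splines in the plane.

Multigrid theory offers a way to handle fractional Sobolev norms. In their analysis of the V-cycle for space fractional equations, Jiang and Xu \cite{JX} move $\beta$ derivatives from the finer argument of the bilinear form to the coarser one, and then apply inverse inequalities. Interactions between levels are thus seen to decay geometrically, and the subspace correction theory of \cite{Xu} gives level independent bounds without any regularity assumption. For recent multigrid results on adaptive meshes, see \cite{FHMP}.

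We use the idea of \cite{JX} to construct a V-cycle $B$ for (\ref{system}) with the following properties.
\begin{itemize}
\item The condition number of $BA$ is bounded independently of $N$, $X$ and $D$, for every dimension $d$ and every real $s>d/2$ (Theorem \ref{main}).
\item The setup takes $O(N\log N)$ operations. The storage and the cost of one cycle are $O(N)$. These bounds do not depend on the distances between the points (Theorem \ref{cost}).
\end{itemize}
This solves the trace norm problem above, and it gives a solver of nearly linear complexity for Mat\'ern systems on arbitrary points.

The obstacle to a multilevel treatment is the following. Where the points gather near a curve or a surface, the data determine a local polynomial only in part, and the free parts must be chosen consistently in overlapping cells. We drop the consistency requirement. We allow one polynomial for each \emph{chain} of nested cells, and we weight the chain by a product of B-spline refinement coefficients. The chains form a tree, on which a quadratic energy can be minimized exactly. This tree may be exponentially large, but the recursion depends only on the last cell of a chain. Averaging over the chains then produces an interpolant. No constant is lost from one level to the next, because the weights that enter a cell sum to at most one, and the argument of \cite{JX} bounds the sum over the levels.

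Several ingredients have precedents. Two-sweep Riccati recursions on trees were developed in \cite{CWB}. Trees of overlapping regions with tapered averaging were used in \cite{IFW} to remove blocking artifacts from estimates. Unfolding a graph into a tree is familiar from belief propagation \cite{WF}. The new points here are the use of refinement coefficients as weights, the linear cost that results, and the uniform equivalence with $A^{-1}$.

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $d$ and $s$, and $a\approx b$ if $a\lesssim b\lesssim a$. Distances and diameters in $\R^d$ are taken in the maximum norm $|\cdot|$, and $Q(x,\rho)=\{x':|x'-x|\le\rho\}$. The Euclidean norm is $\|\cdot\|_2$.

Section \ref{sec2} states the problem and builds the hierarchy of cells. Section \ref{sec3} gives the algorithm and reduces its analysis to two constants, which are estimated in Section \ref{sec4}. Section \ref{sec5} treats the implementation and the complexity.

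\section{The model problem and its multilevel discretization}\label{sec2}

\subsection{The model problem}
For $t\ge0$, the space $H^t(\R^d)$ carries the inner product
$$(F,G)_{H^t}=\int_{\R^d}(1+\|\xi\|_2^2)^t\,\hat F(\xi)\overline{\hat G(\xi)}\,d\xi,$$
where the Fourier transform is unitary. Fix $s>d/2$ and put $\nu=s-d/2$. Functions in $H^s$ are continuous. We assume that $\Phi$ is the reproducing kernel of $H^s(\R^d)$ for a Hilbert norm $\|\cdot\|_\Phi$ such that
\begin{equation}\label{native}
c_\Phi\|F\|_{H^s}^2\le\|F\|_\Phi^2\le C_\Phi\|F\|_{H^s}^2
\end{equation}
with positive constants $c_\Phi$, $C_\Phi$. Mat\'ern and Wendland kernels have this property \cite{Wendland}. Stationarity is not required. The finite set $X\neq\emptyset$ and the diagonal matrix $D\ge0$ are arbitrary.

\subsection{The variational formulation}
\begin{definition}
A pair $(F,z)\in H^s(\R^d)\times\R^X$ \emph{fits} $y$ if $F|_X+D^{1/2}z=y$. We set
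$$\Nn(y)=\min\big\{\|F\|_{H^s}^2+\|z\|_2^2:\ (F,z)\text{ fits }y\big\}.$$
\end{definition}

\begin{lemma}\label{variational}
The matrix $A$ is positive definite, and
$$c_A\,\Nn(y)\le y^TA^{-1}y\le C_A\,\Nn(y),\qquad c_A=\min\{1,c_\Phi\},\quad C_A=\max\{1,C_\Phi\}.$$
\end{lemma}
\begin{proof}
Give the pairs the squared norm $\|F\|_\Phi^2+\|z\|_2^2$. The map $J(F,z)=F|_X+D^{1/2}z$ is onto, since $H^s$ contains all smooth bump functions. Its adjoint is $J^*c=(\sum_xc_x\Phi(\cdot,x),D^{1/2}c)$, so $JJ^*=A$ is positive definite. The preimage of $y$ of least norm is $J^*A^{-1}y$, and its squared norm is $y^TA^{-1}y$. Now use (\ref{native}).
\end{proof}

\subsection{The hierarchy of cells}
Let $m=\lfloor s\rfloor+1$ and $r=m+2$, and let $\Pp$ be the space of polynomials of total degree less than $m$. Let $\varphi\in C^m(\R^d)$ be the tensor product cardinal B-spline of order $r$, with support $[0,r]^d$. A \emph{cell} is a pair $\lambda=(j,k)$, where $j=j_\lambda\ge0$ is an integer called the \emph{level} and $k\in\mathbb{Z}^d$. We put
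$$\varphi_\lambda(x)=\varphi(2^jx-k),\qquad S_\lambda=2^{-j}\big(k+[0,r)^d\big),\qquad S_\lambda^*=2^{-j}\big(k+[-1,r+1)^d\big).$$
The function $\varphi_\lambda$ vanishes outside $S_\lambda$. On each level the $\varphi_\lambda$ are nonnegative, linearly independent, and sum to one. For $i\ge j_\lambda$ we have the refinement relation (see \cite{deBoor})
\begin{equation}\label{refine}
\varphi_\lambda=\sum_{j_\kappa=i}a_{\lambda\kappa}\varphi_\kappa,\qquad a_{\lambda\kappa}\ge0,\qquad S_\kappa\subset S_\lambda\ \text{ if }a_{\lambda\kappa}>0 .
\end{equation}
Comparing coefficients gives, for $j\le j_\kappa$ and for $j_\lambda\le i\le j_\kappa$ respectively,
\begin{equation}\label{markov}
\sum_{j_\lambda=j}a_{\lambda\kappa}=1,\qquad a_{\lambda\kappa}=\sum_{j_\mu=i}a_{\lambda\mu}a_{\mu\kappa}.
\end{equation}

A cell $v$ is \emph{active} if $S_v\cap X\ne\emptyset$. For such a cell we fix a point $x_v\in S_v\cap X$ and put $\delta_v=\diam(S_v^*\cap X)$. We call $v$ \emph{terminal} if $\delta_v=0$. In order to skip the levels on which a small cluster looks like a single point, we define
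$$j_v^+=\begin{cases}j_v+1,& v\text{ terminal},\\ \max\{j_v+1,\lfloor\log_2(1/\delta_v)\rfloor\},&\text{otherwise},\end{cases}
\qquad I_v=\{j_v,\ldots,j_v^+-1\}.$$
Since $\delta_v\le(r+2)2^{-j_v}$, every nonterminal active cell satisfies
\begin{equation}\label{delta}
2^{-j_v^+-1}<\delta_v\le(2r+4)2^{-j_v^+}.
\end{equation}

\begin{definition}
The \emph{roots} are the active cells of level $0$. The \emph{children} of a nonterminal active cell $v$ are the active cells $w$ of level $j_v^+$ with $a_{vw}>0$; we then write $v\to w$. Terminal cells have no children. The \emph{nodes} are the roots and all their descendants.
\end{definition}

A node may have several parents. Let $j_v\le i\le j_v^+$, and let $\lambda$ be an active cell of level $i$ with $a_{v\lambda}>0$. Then $x_\lambda\in S_v$ by (\ref{refine}), and therefore
\begin{equation}\label{near}
|x_\lambda-x_v|\le\delta_v\le(2r+4)2^{-i},\qquad S_\lambda\subset Q\big(x_v,(3r+4)2^{-i}\big).
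\end{equation}
For given $v$ and $i$ there are thus $O(1)$ such cells $\lambda$. In particular, a node has $O(1)$ children.

\begin{lemma}\label{size}
The number of nodes and the number of edges $v\to w$ are $O(N)$.
\end{lemma}
\begin{proof}
There are at most $r^dN$ roots. If $u\to v$, then (\ref{delta}) for $u$ gives points $x,x'\in X$ with $|x-x'|\approx2^{-j_v}$ and $|x-x_v|\lesssim2^{-j_v}$. The well-separated pair decomposition \cite{CK} provides $O(N)$ pairs $(b,b')\in X\times X$ with the following property: for any distinct $x,x'\in X$, one of these pairs satisfies $|x-b|+|x'-b'|\le\frac12|b-b'|$. Assign such a pair to $v$. Then $2^{-j_v}\approx|b-b'|$ and $|x_v-b|\lesssim2^{-j_v}$, so each pair is assigned to $O(1)$ cells. The bound for the edges follows because each node has $O(1)$ children.
\end{proof}

We next attach norms on $\Pp$ to a node $v$. For $P=\sum_\gamma p_\gamma(x-x_v)^\gamma$, with $|\gamma|$ the order of the multi-index $\gamma$, let
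$$\|P\|_{v,i}^2=\sum_\gamma4^{i(\nu-|\gamma|)}p_\gamma^2,\qquad
\|P\|_v^2=\sum_\gamma\frac{p_\gamma^2}{g_{v,\gamma}},\qquad g_{v,\gamma}=\sum_{i\in I_v}4^{-i(\nu-|\gamma|)}.$$
Minimizing each coefficient separately shows that
\begin{equation}\label{split}
\|P\|_v^2=\min\Big\{\sum_{i\in I_v}\|q_i\|_{v,i}^2:\ q_i\in\Pp,\ \sum_{i\in I_v}q_i=P\Big\}.
\end{equation}
By scaling and the equivalence of norms on $\Pp$,
\begin{equation}\label{scaling}
\|P\|_{v,i}\approx2^{is}\|P\|_{L^2(Q)}
\end{equation}
for every cube $Q$ of side $\approx2^{-i}$ at distance $\lesssim2^{-i}$ from $x_v$.

\section{Multigrid algorithm}\label{sec3}
This section defines the V-cycle and identifies the energy that it minimizes.

\subsection{Algorithm}
At a node $v$, a polynomial is stored as the vector $(p_\gamma)$ of its coefficients about $x_v$. Let $e$ be the unit vector for $\gamma=0$, let $G_v=\operatorname{diag}(g_{v,\gamma})$, and let $T_{wv}$ be the matrix that changes the center of expansion from $x_v$ to $x_w$. All these objects have the fixed size $\dim\Pp$. For terminal $v$, put
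$$\sigma_v=4^{-\nu j_v}+D_{x_v}.$$

\medskip
\noindent{\bf Setup.} From fine levels to coarse levels, compute
\begin{equation}\label{riccati}
H_v=\begin{cases}\sigma_v^{-1}ee^T,&v\text{ terminal},\\[1mm]
\displaystyle\sum_{w:\,v\to w}a_{vw}T_{wv}^TH_wL_wT_{wv},&\text{otherwise},\end{cases}
\qquad L_v=(I+G_vH_v)^{-1}.
\end{equation}
From coarse levels to fine levels, compute $\omega_v=1$ at the roots and $\omega_v=\sum_{u:\,u\to v}\omega_ua_{uv}$ at the other nodes.

\medskip
\noindent{\bf V-cycle.} For $y\in\R^X$, the vector $By$ is obtained in three steps.

Step 1 (restriction). From fine levels to coarse levels, set $b_v=\sigma_v^{-1}y_{x_v}e$ if $v$ is terminal, and otherwise
$$b_v=\sum_{w:\,v\to w}a_{vw}T_{wv}^TL_w^Tb_w.$$

Step 2 (prolongation and correction). From coarse levels to fine levels, set
$$\bar p_v=L_v\Big(\omega_vG_vb_v+\sum_{u:\,u\to v}a_{uv}T_{vu}\bar p_u\Big).$$

Step 3 (output). For $x\in X$, set
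$$(By)_x=\sum_{v\text{ terminal},\ x_v=x}\sigma_v^{-1}\big(\omega_vy_x-e^T\bar p_v\big).$$

The operator $B$ is used in the conjugate gradient method, or in the iteration
\begin{equation}\label{iteration}
c^{n+1}=c^n+\tau B(y-Ac^n).
\end{equation}

\subsection{A general framework}
A \emph{chain} is a sequence $\pi=(v_0\to\cdots\to v_n)$, $n\ge0$, that starts at a root. Its last node is $v(\pi)$, and its weight is $\omega_\pi=a_{v_0v_1}\cdots a_{v_{n-1}v_n}$, with $\omega_\pi=1$ if $n=0$. The chain is \emph{terminal} if $v(\pi)$ is terminal. Removing the last node gives the chain $\pi^-$. The recursion for $\omega_v$ shows that
$$\omega_v=\sum_{\pi:\,v(\pi)=v}\omega_\pi .$$

A \emph{field} $\mathbf P=(P_\pi)$ assigns a polynomial in $\Pp$ to each chain. With the convention $P_{\pi^-}=0$ for $n=0$, its energy is
\begin{equation}\label{energy}
\E(\mathbf P,y)=\sum_\pi\omega_\pi\|P_\pi-P_{\pi^-}\|_{v(\pi)}^2
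+\sum_{\pi\text{ terminal}}\omega_\pi\,\frac{\big(y_{x_{v(\pi)}}-P_\pi(x_{v(\pi)})\big)^2}{\sigma_{v(\pi)}}.
\end{equation}
Chains and fields occur only in the analysis.

\begin{lemma}\label{dp}
The algorithm is well defined, $B$ is symmetric, and
$$y^TBy=\min_{\mathbf P}\E(\mathbf P,y).$$
For the minimizing field, $\bar p_v$ is the coefficient vector of $\sum_{v(\pi)=v}\omega_\pi P_\pi$.
\end{lemma}
\begin{proof}
The energy is a quadratic form in $(\mathbf P,y)$ that is positive definite in $\mathbf P$. Hence the minimizer is unique and linear in $y$, and the minimum is a quadratic form in $y$.

Let $\pi$ end at $v$. Collect the terms of (\ref{energy}) that belong to $\pi$ or to a continuation of $\pi$, and divide them by $\omega_\pi$. The resulting expression has the same form for all chains that end at $v$. Let $W_v(p)$ be its minimum when $P_{\pi^-}$ has the coefficients $p$ about $x_v$. Let $U_v(p)$ be its minimum when the term $\|P_\pi-P_{\pi^-}\|_v^2$ is left out and $P_\pi$ has the coefficients $p$. Continuations through different children have no free variable in common, so
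$$W_v(p)=\min_{p'}\big[(p'-p)^TG_v^{-1}(p'-p)+U_v(p')\big],\qquad
U_v(p)=\sum_{w:\,v\to w}a_{vw}W_w(T_{wv}p).$$
For terminal $v$, the second formula is replaced by $U_v(p)=\sigma_v^{-1}(y_{x_v}-e^Tp)^2$.

We claim that $U_v(p)=p^TH_vp-2b_v^Tp+\text{const}$, with $H_v$ symmetric and positive semidefinite. This is clear for terminal $v$. If it holds at $v$, then $I+G_vH_v$ is invertible, and the minimum defining $W_v$ is attained at
\begin{equation}\label{feedback}
p'=L_v(p+G_vb_v).
\end{equation}
Using $I-H_vL_vG_v=L_v^T$, we get
$$\tfrac12\nabla W_v(p)=G_v^{-1}(p-p')=H_vp'-b_v=H_vL_vp-L_v^Tb_v.$$
Since $W_v$ is a convex quadratic function, $H_vL_v$ is symmetric and positive semidefinite. The claim follows by induction from fine to coarse, in view of (\ref{riccati}) and Step 1.

By (\ref{feedback}), the coefficient vectors of the minimizer satisfy $p_\pi=L_v(T_{vu}p_{\pi^-}+G_vb_v)$ when $\pi$ ends with $u\to v$, and $p_\pi=L_vG_vb_v$ at a root. Multiplying by $\omega_\pi$ and summing over the chains that end at $v$ gives the recursion of Step 2. This proves the assertion on $\bar p_v$.

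Finally, the gradient of $\min_{\mathbf P}\E$ with respect to $y$ equals $\nabla_y\E$ at the minimizer. By (\ref{energy}) and Step 3, this is $2By$. So $B$ is the symmetric matrix of the quadratic form $\min_{\mathbf P}\E$.
\end{proof}

Let $C_0$ and $C_1$ be constants with the following properties for all $y\in\R^X$.

1. For each pair $(F,z)$ that fits $y$, there is a field $\mathbf P$ with
\begin{equation}\label{C0}
\E(\mathbf P,y)\le C_0\big(\|F\|_{H^s}^2+\|z\|_2^2\big).
\end{equation}

2. For each field $\mathbf P$, there is a pair $(F,z)$ that fits $y$ with
\begin{equation}\label{C1}
\|F\|_{H^s}^2+\|z\|_2^2\le C_1\,\E(\mathbf P,y).
\end{equation}

Taking minima and using Lemmas \ref{variational} and \ref{dp}, we obtain the following criterion.

\begin{lemma}\label{framework}
We have $C_1^{-1}\Nn(y)\le y^TBy\le C_0\,\Nn(y)$. The eigenvalues of $BA$ lie in the interval $[1/(C_1C_A),\,C_0/c_A]$.
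\end{lemma}

\section{Convergence analysis}\label{sec4}
We begin with two properties of the hierarchy. The first is the reason why no constant accumulates over the levels.

\begin{lemma}\label{mass}
For every cell $\lambda$ of level $i$,
\begin{equation}\label{masseq}
\sum_{v:\ i\in I_v}\omega_va_{v\lambda}\le1,
\end{equation}
where the sum runs over nodes. In particular, $\omega_v\le1$ for every node $v$.
\end{lemma}
\begin{proof}
For cells of equal level, $a_{v\lambda}$ is $1$ if $v=\lambda$ and $0$ otherwise. This gives the case $i=0$. It also shows that (\ref{masseq}) implies $\omega_v\le1$.

Assume (\ref{masseq}) on level $i$, and let $\lambda$ have level $i+1$. A node $v$ with $i+1\in I_v$ either has $i\in I_v$ or has level $i+1$. Among the nodes of the second kind, only $\lambda$ can contribute. If $\lambda$ is a node, it contributes $\omega_\lambda=\sum_{u\to\lambda}\omega_ua_{u\lambda}$, and each of its parents satisfies $i\in I_u$ and $i+1\notin I_u$. Hence, by (\ref{markov}),
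$$\sum_{v:\ i+1\in I_v}\omega_va_{v\lambda}\le\sum_{u:\ i\in I_u}\omega_ua_{u\lambda}
=\sum_{j_\kappa=i}\Big(\sum_{u:\ i\in I_u}\omega_ua_{u\kappa}\Big)a_{\kappa\lambda}\le\sum_{j_\kappa=i}a_{\kappa\lambda}=1,$$
which completes the induction.
\end{proof}

Put $I_v^*=I_v$ if $v$ is not terminal, and $I_v^*=\{j_v,j_v+1,\ldots\}$ if $v$ is terminal.

\begin{lemma}\label{overlap}
Let $i\ge0$, and let $Q$ be a cube of side $2^{-i}$. There are $O(1)$ nodes $v$ with $i\in I_v^*$ and $x_v\in Q$. In particular, each $x\in X$ equals $x_v$ for $O(1)$ terminal nodes $v$.
\end{lemma}
\begin{proof}
These nodes have levels at most $i$, and $S_v$ meets $Q$. So there are $O(1)$ of them on each level. It suffices to show that any two of them, $u$ and $v$, satisfy $2^{j_v-j_u}\le2r+5$.

Suppose not. Then $j_v>j_u\ge0$, so $v$ has a parent $w$. The set $Y=S_w^*\cap X$ contains $x_v$, and by (\ref{delta}),
$$2^{-j_v-1}<\diam Y\le(2r+4)2^{-j_v}.$$
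Since $|x_u-x_v|\le2^{-i}\le2^{-j_v}$, every point of $Y$ is within $(2r+5)2^{-j_v}<2^{-j_u}$ of $x_u$. Thus $Y\subset S_u^*$ and $\delta_u>2^{-j_v-1}$. It follows that $u$ is not terminal and that $j_u^+\le j_v\le i$. This contradicts $i\in I_u^*$.

The last assertion follows by taking $i$ larger than the levels of all nodes.
\end{proof}

We now estimate $C_0$, using the classical description of smoothness by local polynomial approximation.

\begin{lemma}\label{decomposition}
Inequality (\ref{C0}) holds with $C_0\lesssim1$.
\end{lemma}
\begin{proof}
Let $(F,z)$ fit $y$. For a node $v$ and $i\in I_v^*$, put
$$Q_{v,i}=Q\big(x_v,(2r+6)2^{-i}\big),\qquad \epsilon_{v,i}=2^{is}\min_{P\in\Pp}\|F-P\|_{L^2(Q_{v,i})}.$$
For fixed $i$, these cubes have bounded overlap by Lemma \ref{overlap}. Split $F$ into its parts with frequencies $\|\xi\|_2\le2^i$ and $\|\xi\|_2>2^i$. Approximate the first part by the Bramble--Hilbert lemma and the second by zero. This gives
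$$\sum_{v:\ i\in I_v^*}\epsilon_{v,i}^2\lesssim4^{is}\int_{\R^d}\min\{1,4^{-im}\|\xi\|_2^{2m}\}\,|\hat F(\xi)|^2\,d\xi.$$
Because $0<s<m$, we have $\sum_i4^{is}\min\{1,4^{-im}\|\xi\|_2^{2m}\}\lesssim\|\xi\|_2^{2s}$. Therefore
\begin{equation}\label{besov}
\sum_v\sum_{i\in I_v^*}\epsilon_{v,i}^2\lesssim\|F\|_{H^s}^2 .
\end{equation}

Let $\Pi_{v,i}\in\Pp$ be the $L^2$ projection of $F$ on the cube $Q(x_v,2^{-i})$. We claim that
\begin{equation}\label{differences}
\begin{aligned}
\|\Pi_{v,i}-\Pi_{v,i-1}\|_{v,i}&\lesssim\epsilon_{v,i}&&\text{for }i\in I_v^*,\ i>j_v,\\
\|\Pi_{v,j_v}-\Pi_{u,j_v-1}\|_{v,j_v}&\lesssim\epsilon_{v,j_v}&&\text{for }u\to v.
\end{aligned}
\end{equation}
In both cases, with $i=j_v$ in the second, the two projections are taken on subcubes of $Q_{v,i}$ of side $\approx2^{-i}$; see (\ref{near}). Let $P$ attain $\epsilon_{v,i}$. On its own cube, each projection differs from $P$ by at most $2^{-is}\epsilon_{v,i}$ in $L^2$. So (\ref{scaling}) gives (\ref{differences}). At a root $v$, we also have $\|\Pi_{v,0}\|_{v,0}\lesssim\|F\|_{L^2(Q_{v,0})}$.

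Define $P_\pi=\Pi_{v,j_v^+-1}$ with $v=v(\pi)$. If $\pi$ ends with $u\to v$, then $j_u^+=j_v$ and
$$P_\pi-P_{\pi^-}=(\Pi_{v,j_v}-\Pi_{u,j_v-1})+\sum_{i\in I_v,\ i>j_v}(\Pi_{v,i}-\Pi_{v,i-1}).$$
At a root, the first bracket is replaced by $\Pi_{v,0}$. By (\ref{split}), (\ref{differences}) and $\omega_v\le1$, the first sum in (\ref{energy}) is bounded by a constant times
$$\|F\|_{L^2}^2+\sum_v\sum_{i\in I_v}\epsilon_{v,i}^2 .$$

Now let $\pi$ end at a terminal node $v$, and write $x=x_v$. Then $P_\pi=\Pi_{v,j_v}$. The projections reproduce constants and are uniformly bounded in the maximum norm. As $F$ is continuous, $\Pi_{v,i}(x)\to F(x)$ for $i\to\infty$. By (\ref{differences}) and $\nu>0$,
$$|F(x)-P_\pi(x)|^2\lesssim\Big(\sum_{i>j_v}2^{-i\nu}\epsilon_{v,i}\Big)^2\lesssim4^{-\nu j_v}\sum_{i>j_v}\epsilon_{v,i}^2 .$$
Since $y_x=F(x)+D_x^{1/2}z_x$, the Cauchy--Schwarz inequality gives
$$\sigma_v^{-1}\big(y_x-P_\pi(x)\big)^2\le4^{\nu j_v}|F(x)-P_\pi(x)|^2+z_x^2\lesssim\sum_{i>j_v}\epsilon_{v,i}^2+z_x^2.$$
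Multiply by $\omega_\pi$ and sum, using $\omega_v\le1$ and the last assertion of Lemma \ref{overlap}. Together with (\ref{besov}), this proves the lemma.
\end{proof}

The estimate of $C_1$ rests on a strengthened Cauchy--Schwarz inequality, which we prove by the transfer of derivatives used in \cite{JX}. Let $\beta=\min\{s,m-s\}>0$.

\begin{lemma}\label{scs}
Let $R_\lambda\in\Pp$ be nonzero for only finitely many cells $\lambda$, and put
$$f_i=\sum_{j_\lambda=i}\varphi_\lambda R_\lambda,\qquad \rho_i^2=4^{is}\sum_{j_\lambda=i}\|R_\lambda\|_{L^2(S_\lambda)}^2 .$$
Then
$$|(f_i,f_l)_{H^s}|\lesssim2^{-\beta|l-i|}\rho_i\rho_l,\qquad \Big\|\sum_if_i\Big\|_{H^s}^2\lesssim\sum_i\rho_i^2 .$$
\end{lemma}
\begin{proof}
For $j_\lambda=i$ and $|\gamma|\le m$, scaling gives $\|\partial^\gamma(\varphi_\lambda R_\lambda)\|_{L^2}\lesssim2^{i|\gamma|}\|R_\lambda\|_{L^2(S_\lambda)}$. Each point lies in $r^d$ of the sets $S_\lambda$ of one level. Hence the inverse inequality
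$$\|f_i\|_{H^t}\lesssim2^{i(t-s)}\rho_i$$
holds for $t=0$ and $t=m$. By H\"older's inequality in the Fourier variable, it holds for all $0\le t\le m$. For $i\le l$, we move the factor $(1+\|\xi\|_2^2)^{\beta/2}$ from $\hat f_l$ to $\hat f_i$ and obtain
$$|(f_i,f_l)_{H^s}|\le\|f_i\|_{H^{s+\beta}}\|f_l\|_{H^{s-\beta}}\lesssim2^{-\beta(l-i)}\rho_i\rho_l .$$
The symmetric matrix $(2^{-\beta|l-i|})$ has bounded row sums, which gives the second inequality.
\end{proof}

\begin{lemma}\label{extension}
Inequality (\ref{C1}) holds with $C_1\lesssim1$. The pair $(F,z)$ can be chosen to depend linearly on $(\mathbf P,y)$.
\end{lemma}
\begin{proof}
Write $\E=\E(\mathbf P,y)$. In sums over chains, $v$ stands for $v(\pi)$.

We first absorb the misfit at the terminal chains. For such a chain, let $t_\pi=\sigma_v^{-1}(y_{x_v}-P_\pi(x_v))$. Put $z_\pi=D_{x_v}^{1/2}t_\pi$, and add the constant $4^{-\nu j_v}t_\pi$ to $P_\pi$. We have
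$$\|4^{-\nu j_v}t_\pi\|_v^2+z_\pi^2=\sigma_vt_\pi^2,$$
which is the misfit term of $\pi$ in (\ref{energy}) without its weight. Terminal chains have no continuation, so no other increment changes. The modified field, still denoted by $(P_\pi)$, satisfies
\begin{equation}\label{terminalfit}
P_\pi(x_v)+D_{x_v}^{1/2}z_\pi=y_{x_v}\qquad\text{for terminal }\pi .
\end{equation}
Split each increment as $P_\pi-P_{\pi^-}=\sum_{i\in I_v}q_{\pi,i}$, using the minimizer in (\ref{split}). Then
\begin{equation}\label{budget}
\sum_\pi\omega_\pi\sum_{i\in I_v}\|q_{\pi,i}\|_{v,i}^2+\sum_{\pi\text{ terminal}}\omega_\pi z_\pi^2\le2\E .
\end{equation}

Next we average over the chains. For an active cell $\lambda$ of level $i$, define
$$R_\lambda=\sum_{\pi:\ i\in I_v}\omega_\pi a_{v\lambda}\,q_{\pi,i}.$$
Let $R_\lambda=0$ for inactive cells, and put $F=\sum_\lambda\varphi_\lambda R_\lambda$. By Lemma \ref{mass}, the weights in $R_\lambda$ sum to at most one. The Cauchy--Schwarz inequality, (\ref{near}) and (\ref{scaling}) therefore give
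$$4^{is}\|R_\lambda\|_{L^2(S_\lambda)}^2\le\sum_{\pi:\ i\in I_v}\omega_\pi a_{v\lambda}4^{is}\|q_{\pi,i}\|_{L^2(S_\lambda)}^2
\lesssim\sum_{\pi:\ i\in I_v}\omega_\pi a_{v\lambda}\|q_{\pi,i}\|_{v,i}^2 .$$
For given $v$ and $i\in I_v$, only $O(1)$ active cells of level $i$ have $a_{v\lambda}>0$, and $a_{v\lambda}\le1$. Summing over $\lambda$ and using Lemma \ref{scs} and (\ref{budget}), we get $\|F\|_{H^s}^2\lesssim\E$.

It remains to compute $F$ on $X$. Put $\theta_\pi=\omega_\pi\varphi_v\ge0$. The splines of inactive cells vanish on $X$. So (\ref{refine}) gives the following identities on $X$:
$$F=\sum_\pi\theta_\pi(P_\pi-P_{\pi^-}),\qquad
\theta_\pi=\sum_{\pi':\ (\pi')^-=\pi}\theta_{\pi'}\quad\text{for nonterminal }\pi .$$
The second identity makes the first sum telescope. Since the splines of the roots sum to one on $X$, we obtain
\begin{equation}\label{telescoped}
F=\sum_{\pi\text{ terminal}}\theta_\pi P_\pi,\qquad\sum_{\pi\text{ terminal}}\theta_\pi=1\qquad\text{on }X .
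\end{equation}
If $\pi$ is terminal, $x\in X$ and $\theta_\pi(x)\ne0$, then $x=x_v$. Define $z_x=\sum_{\pi\text{ terminal}}\theta_\pi(x)z_\pi$. By (\ref{terminalfit}) and (\ref{telescoped}), the pair $(F,z)$ fits $y$. By Jensen's inequality and $\varphi_v\le1$,
$$\|z\|_2^2\le\sum_{\pi\text{ terminal}}\theta_\pi(x_v)z_\pi^2\le\sum_{\pi\text{ terminal}}\omega_\pi z_\pi^2\le2\E .$$
Every step of the construction is linear in $(\mathbf P,y)$.
\end{proof}

\begin{theorem}\label{main}
Let $d\ge1$ and $s>d/2$. There is a constant $C=C(d,s)$ such that, for every finite set $X\subset\R^d$ and every diagonal matrix $D\ge0$,
\begin{equation}\label{equivalence}
C^{-1}\Nn(y)\le y^TBy\le C\,\Nn(y),\qquad y\in\R^X.
\end{equation}
For every kernel that satisfies (\ref{native}),
$$\frac{\lambda_{\max}(BA)}{\lambda_{\min}(BA)}\le\varkappa:=C^2\,\frac{C_A}{c_A}.$$
With $\tau=c_A/C$, each step of (\ref{iteration}) reduces the error in the norm $\|c\|_A=(c^TAc)^{1/2}$ at least by the factor $1-1/\varkappa$.
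\end{theorem}
\begin{proof}
By Lemmas \ref{decomposition} and \ref{extension}, we may take $C_0=C_1=C(d,s)$ in Lemma \ref{framework}. This gives the first two assertions. The operator $I-\tau BA$ is self-adjoint in the inner product of $A$, and its eigenvalues lie in $[0,1-1/\varkappa]$.
\end{proof}

\begin{remark}
Changing the length scale of the kernel amounts to dilating $X$, and changing its amplitude amounts to scaling $D$. After this normalization, the bound $\varkappa$ is therefore uniform in both parameters. Moreover, the kernel enters only through Lemma \ref{variational}. By the Sobolev extension theorem, the result also covers kernels with native space $H^s(\Omega)$, where $\Omega\supset X$ is a bounded Lipschitz domain.
\end{remark}

\section{Implementation}\label{sec5}
We count operations on exact real numbers. Arithmetic, comparisons, $\exp$, $\log$ and the integer part have unit cost. As is customary for compressed quadtrees \cite{HP}, so does finding the smallest dyadic interval that contains two distinct nonnegative numbers. Since $\Nn$ is invariant under translations, we may assume that $X\subset[0,\infty)^d$.

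\subsection{The nodes and the transfer matrices}\label{sec51}
Sort $X$ in Morton order. That is, two points are compared by finding the smallest dyadic cube that contains both, and then comparing their subcubes in lexicographic order. The points in any dyadic cube are consecutive in this order. Store them in a balanced binary tree that records the bounding box of each subtree. This takes $O(N\log N)$ operations and $O(N)$ storage.

For any dyadic cube, binary search now finds a point of $X$ in it, if there is one, and the bounding box of all such points, in $O(\log N)$ operations. The sets $S_v$ and $S_v^*$ are unions of $O(1)$ dyadic cubes. Hence $O(\log N)$ operations decide whether $v$ is active and produce $x_v$, $\delta_v$ and $j_v^+$. Starting from the roots, we test at each node the $O(1)$ possible children allowed by (\ref{near}). A second search tree ensures that each node is processed only once.

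For $d=1$, $\lambda=(j,k)$, $\kappa=(i,l)$ and $n=2^{i-j}$, the number $a_{\lambda\kappa}$ is the coefficient of $t^{\,l-nk}$ in
$$n^{1-r}(1-t^n)^r(1-t)^{-r}.$$
Explicitly,
$$a_{\lambda\kappa}=n^{1-r}\sum_{0\le h\le r,\ n(k+h)\le l}(-1)^h\binom rh\binom{l-n(k+h)+r-1}{r-1}.$$
For $d>1$, it is a product of $d$ such numbers. Each $g_{v,\gamma}$ is a geometric sum, and $T_{wv}$ is given by the binomial theorem. All these quantities cost $O(1)$ operations, however many levels are skipped.

\subsection{Computational complexity}
\begin{theorem}\label{cost}
The setup takes $O(N\log N)$ operations and $O(N)$ storage. One V-cycle takes $O(N)$ operations. The constants depend only on $d$ and $s$.
\end{theorem}
\begin{proof}
By Lemma \ref{size} and Section \ref{sec51}, the nodes and edges are generated and sorted by level in $O(N\log N)$ operations. The remaining setup and Steps 1--3 use $O(1)$ operations for each node and each edge.
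\end{proof}

We combine this with the classical fast summation by Chebyshev interpolation (see e.g., \cite{FD}). An evaluation of the kernel counts as one operation.

\begin{corollary}\label{solver}
Let $\Phi$ be the Mat\'ern kernel (\ref{matern}) with any $\nu>0$. Let $R\ge2$ be such that $R^{-1}\le|x-x'|\le R$ for all distinct $x,x'\in X$, and let $0<\varepsilon<1$. A vector $\tilde c$ with $\|c-\tilde c\|_A\le\varepsilon\|c\|_A$ can be computed in $O(N\log^{2d+2}(R/\varepsilon))$ operations.
\end{corollary}
\begin{proof}
Put $\ell=\log(R/\varepsilon)$, and note that $N\lesssim R^{2d}$. Interpolating $y$ by disjoint bumps of radius $1/(3R)$ gives $\Nn(y)\lesssim R^{2\nu}\|y\|_2^2$. Thus $\lambda_{\min}(A)\gtrsim R^{-2\nu}$.

Each pair of distinct points lies in exactly one pair of dyadic cubes of equal size whose closures are disjoint while the closures of their parents are not. Only $O(\log R)$ sizes occur. For each size, a cube has $O(1)$ partners. Consider such a pair of cubes, of side $h$. On a complex neighborhood of width $\approx h$, the function $t=(\sum_k(x_k-x_k')^2)^{1/2}$ stays in the sector $|\arg t|\le\pi/4$, where $t^\nu\mathrm K_\nu(t)$ is holomorphic and bounded. Hence tensor Chebyshev interpolation of degree $n$ approximates $\Phi$ on the pair with error $\lesssim\vartheta^n$, for some $\vartheta=\vartheta(d)<1$.

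Keeping the diagonal exact, we obtain a symmetric matrix $\tilde A$ with $\|A-\tilde A\|_2\lesssim N\vartheta^n$. It can be applied in $O(Nn^{2d}\log R)$ operations. A degree $n\approx\ell$ ensures that $(1-\varepsilon/4)A\le\tilde A\le(1+\varepsilon/4)A$, and then $\|c-\tilde A^{-1}y\|_A\le\frac\varepsilon3\|c\|_A$. By Theorem \ref{main}, the matrix $B\tilde A$ has bounded condition number. So $O(\ell)$ preconditioned conjugate gradient steps for $\tilde A$ give the required accuracy.
\end{proof}

The dependence on $R$ comes only from the product with $K$. If the coordinates are fixed point numbers with $b$ bits, then $\log R=O(b)$.

\subsection{Fitting a Sobolev function to data}
We finish with the extension problem of Section \ref{sec1}. Here $D=0$.

\begin{corollary}\label{whitney}
Let $s>d/2$, and let $y$ be given on an arbitrary set $X\subset\R^d$ of $N$ points.
\begin{enumerate}
\item The least $H^s$ norm of an interpolant of $y$ can be computed within a factor $C(d,s)$, using $O(N\log N)$ operations and $O(N)$ storage.
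\item Given $M$ further points, $O((N+M)\log(N+M))$ operations produce the values at these points of an interpolant $F$ with $\|F\|_{H^s}^2\lesssim\Nn(y)$. This interpolant depends linearly on $y$.
\item Let $s$ be an integer, and dilate $X$ so that $\diam X\le1$. Let the columns of $Z$ be a basis for the restrictions to $X$ of the polynomials of degree less than $s$. Put $B_0=B-BZ(Z^TBZ)^{-1}Z^TB$. Then $B_0$ can be applied in $O(N)$ operations, and
\begin{equation}\label{tps}
y^TB_0y\approx\inf\big\{\|\nabla^sF\|_{L^2}^2:\ F\in H^s_{\rm loc}(\R^d),\ F|_X=y\big\}.
\end{equation}
\end{enumerate}
\end{corollary}
\begin{proof}
The first assertion follows from (\ref{equivalence}) and Theorem \ref{cost}.

For the second, build the nodes for all $N+M$ points. Set $\sigma_v^{-1}=0$ at each terminal node whose point carries no datum. This only deletes the corresponding misfit terms from (\ref{energy}). The proofs of Lemmas \ref{dp}, \ref{decomposition} and \ref{extension} apply with $t_\pi=0$ on those chains, and with the fit required only on $X$. Lemma \ref{extension}, applied to the minimizing field, gives the interpolant $F$. By (\ref{telescoped}) and Lemma \ref{dp}, its value at a further point $x$ is the sum of $\varphi_v(x)e^T\bar p_v$ over the terminal nodes with $x_v=x$.

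For the third, note that $Z$ has $O(1)$ columns, and that
$$y^TB_0y=\min_{\deg P<s}(y-P|_X)^TB(y-P|_X)\approx\min_{\deg P<s}\Nn(y-P|_X).$$
If $G$ interpolates $y-P|_X$, then $G+P$ interpolates $y$ and $\|\nabla^s(G+P)\|_{L^2}\lesssim\|G\|_{H^s}$. Conversely, let $F$ interpolate $y$. Choose $x\in X$, and a translate $\chi$ of a fixed smooth cutoff that equals one on $Q(x,1)$ and is supported in $Q(x,2)$. The Bramble--Hilbert lemma gives $P$ of degree less than $s$ with $\|\chi(F-P)\|_{H^s}\lesssim\|\nabla^sF\|_{L^2}$. The function $\chi(F-P)$ interpolates $y-P|_X$, and (\ref{tps}) follows.
\end{proof}

Up to normalization, the matrix of the quadratic form on the right of (\ref{tps}) maps the data to the kernel coefficients of the polyharmonic spline interpolant (see \cite{Wendland}). Thus $B_0$ is a uniform preconditioner for polyharmonic splines, including thin plate splines ($d=s=2$).

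\begin{remark}
The evaluation points in Corollary \ref{whitney} are given in advance, whereas the algorithm of \cite{FIL2} for $p>d$ also answers later queries. Our constants depend on $d$ and $s$ and have not been optimized. All statements concern exact arithmetic; we have not analyzed rounding errors or run numerical experiments.
\end{remark}

\end{document}
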